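\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem*{theo}{Theorem}
\newtheorem*{con}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\Qp{\mathbb Q_p}\def\bQp{\overline{\mathbb Q}_p}
\def\O{\mathcal O}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cV{\mathcal V}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\m{\mathfrak m}\def\fa{\mathfrak a}\def\p{\mathfrak p}\def\q{\mathfrak q}
\def\gl{\mathfrak{gl}}\def\hg{\hat{\mathfrak g}}\def\hG{\hat G}\def\hB{\hat B}\def\bG{\mathbf G}
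\def\rbar{\bar r}\def\rhobar{\bar\rho}\def\eps{\varepsilon}\def\ctimes{\mathbin{\hat\otimes}}
\def\Rinf{R_\infty}\def\Minf{M_\infty}\def\Sinf{S_\infty}\def\Rloc{R^{\mathrm{loc}}}
\def\GL{\operatorname{GL}}\def\SO{\operatorname{SO}}\def\Sp{\operatorname{Sp}}\def\GSp{\operatorname{GSp}}
\def\Gal{\operatorname{Gal}}\def\Ind{\operatorname{Ind}}\def\Hom{\operatorname{Hom}}
\def\Spec{\operatorname{Spec}}\def\WD{\operatorname{WD}}\def\tr{\operatorname{tr}}
\def\pr{\operatorname{pr}}\def\rec{\operatorname{rec}}\def\Frob{\operatorname{Frob}}\def\ord{\mathrm{ord}}

\title[Deformation rings for classical groups]{On the automorphy of potentially semi-stable deformation rings for classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the geometric Breuil--M\'ezard conjecture, in all regular weights and for all types, for every unitary group over a $p$-adic field, including $p=2$ and wildly ramified groups. We also prove it for split symplectic and odd orthogonal groups when $p$ is odd. The proof shows that every component of a potentially semi-stable deformation ring occurs, with the expected rank, in a patched module of algebraic automorphic forms. This extends Tung's theorem for $\GL_2(\Q_2)$ and does not use the $p$-adic local Langlands correspondence.
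\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a finite extension of $\Qp$. Breuil and M\'ezard \cite{BM} predicted that the multiplicity of the special fibre of a potentially semi-stable deformation ring is a linear function of the reduction modulo $p$ of a locally algebraic representation of a compact group. Emerton and Gee \cite{EG} refined this to an identity of cycles for $\GL_n(K)$. We study this identity for the following groups $G$ over $K$:
\begin{itemize}
\item[(U)] the unitary group of any hermitian space over any quadratic \'etale algebra $K'/K$, which is $\GL_n$ when $K'=K\times K$;
\item[(B)] a split odd special orthogonal group;
\item[(C)] a split symplectic group.
\end{itemize}

Let $\rbar$ be a mod $p$ Galois parameter for $G$, with lifting ring $R_{\rbar}$. Each irreducible algebraic representation $V_\lambda$ of $\operatorname{Res}_{K/\Qp}G$ determines regular Hodge--Tate weights. A \emph{component of weight $\lambda$} is an irreducible component $\cC$ of a potentially semi-stable quotient of $R_{\rbar}$ with these weights. It determines a family of tempered $L$-packets. For a finite-dimensional smooth representation $\sigma$ of a compact open subgroup $U_0\subset G(K)$, put
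\[
m(\sigma,\cC)=\sum_{\pi}\dim(\pi\otimes\sigma)^{U_0},
\]
where $\pi$ runs over any one packet of the family. Details are in Sects.~\ref{sec:rep} and~\ref{sec:def}. We state the conjecture in the form that Shotton \cite{Sho} gave to its analogue for $\ell\neq p$.

\begin{con}[Breuil--M\'ezard]
There are effective cycles $Z_a$ on $\Spec R_{\rbar}/\varpi$, indexed by the irreducible smooth mod $p$ representations $a$ of $U_0$, such that for all $\lambda$ and $\sigma$
\[
Z(\lambda,\sigma):=\sum_{\cC\text{ of weight }\lambda}m(\sigma,\cC)\,Z(\O_{\cC}/\varpi)
=\sum_a[\overline{V_\lambda\otimes\sigma}:a]\,Z_a .
\]
\end{con}

\begin{theo}[Kisin, Pa\v sk\=unas, Hu--Tan, Sander, Tung]
The conjecture holds for $\GL_2(\Qp)$, $U_0=\GL_2(\Z_p)$ and the types $\sigma$ of Henniart.
\end{theo}

Most cases are due to Kisin \cite{Kis09}. The last ones, at $p=2$, were settled by Tung \cite{Tung}, to whom we refer for the history. Using Colmez's functor, he showed that the patched module of quaternionic forms is supported on every component, and he deduced cases of the Fontaine--Mazur conjecture. A proof of the odd regular two-dimensional Fontaine--Mazur conjecture over $\Q$ at $p=2$, without residual hypotheses, has since been announced in \cite{OAI}.

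Beyond $\GL_2(\Qp)$ there are results for potentially Barsotti--Tate representations \cite{GK}, for generic tame types \cite{LLLM,FL}, for small crystalline weights \cite{Bar}, and for some representations of $\Gamma_{\Q_{p^2}}$ \cite{Mat}. Bartlett, Le Hung and Levin \cite{BLL} treat all potentially crystalline types for $\GL_3$ in minimal weight when $p\geq5$. Each of these restricts the weight, the type or $\rbar$. Our main result is the following.

\begin{theor}\label{thm:A}
Suppose that $G$ is of type \textup{(U)} and $p$ is arbitrary, or that $G$ is of type \textup{(B)} or \textup{(C)} and $p$ is odd. Then the conjecture holds for every $K$, $\rbar$ and $U_0$.
\end{theor}

As in \cite{Tung}, it comes from a theorem on the support of a patched module. For a tuple $\cC=(\cC_v)_{v\mid p}$ of components, let $\Rinf(\cC)$ be the corresponding quotient of the patched deformation ring.

\begin{theor}\label{thm:B}
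Let $G$ and $p$ be as in Theorem~\ref{thm:A}, and in type \textup{(U)} let $\rbar$ be monomial. There is a global parameter $\rhobar$, which at some place above $p$ is the sum of a Tate twist of $\rbar$ and a hyperbolic parameter, with the following property. For every lattice $W$ in a locally algebraic representation $\bigotimes_{v\mid p}V_{\lambda_v}\otimes\sigma_v$ and every tuple $\cC$ of weight $\lambda$, the patched module $\Minf(W)$ has generic rank $\prod_v m(\sigma_v,\cC_v)$ on every irreducible component of $\Spec\Rinf(\cC)$.
\end{theor}

Colmez's functor is replaced by a local statement. A \emph{diagonal point} is a lift of the trivial representation which is a sum of crystalline characters, has regular weight, and has no two Frobenius eigenvalues whose ratio is a root of unity.

\begin{theor}\label{thm:C}
Let $\cC$ be a component for $\GL_n(K)$. After restriction to any sufficiently large finite extension of $K$, it maps into a semi-stable component containing a diagonal point. If $\cC$ is potentially crystalline, that component can be taken crystalline.
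\end{theor}

To prove Theorem~\ref{thm:C} we forget the Galois action and join two modifications of a bundle on the Fargues--Fontaine curve by linear interpolation. The coordinates we use are modelled on those for based maps from $\mathbb P^1$ to a flag variety \cite{FKMM}. Colmez's theorem that $\overline K$ is dense in $B_{\mathrm{dR}}^+$ restores the Galois action over a finite extension.

Harris's tensor product trick, combined with the method of Khare--Wintenberger as in \cite{BLGGT}, then makes the crystalline components automorphic. We reach the components with monodromy by a parity argument. It is related to Ribet's level raising, and it uses self-duality of patched modules, an idea exploited by Manning \cite{Man}. This works in suitable ranks, and Hida's ordinary projector brings us down to an arbitrary rank. For $p=2$ we follow Thorne's Galois cohomology calculation \cite{Tho}. Since we cannot adjoin $\sqrt{-1}$ at the place of interest, the patched ring has one extra equation, which we handle by using two copies of that place. The passage from supports to cycles is that of \cite{Kis09,GK,EG}.

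Both the statement and the proof of Theorem~\ref{thm:A} use the endoscopic classification \cite{Art,Mok,KMSW,Tai}; see \cite{AGIKMS} for its dependence on the twisted weighted fundamental lemma. For $G=\GL_n$ Labesse's results \cite{Lab} suffice. We do not treat even orthogonal groups, or types (B) and (C) at $p=2$.

Sects.~\ref{sec:rep} and~\ref{sec:def} contain preliminaries, and Sect.~\ref{sec:local} proves Theorem~\ref{thm:C}. Patching is carried out in Sect.~\ref{sec:patch} and applied to automorphy lifting in Sect.~\ref{sec:raise}. Sect.~\ref{sec:ord} constructs the globalization and its ordinary part. Sect.~\ref{sec:main} proves Theorems~\ref{thm:A} and~\ref{thm:B}.

\section*{Notations}

We write $\Gamma_K$ for the absolute Galois group of $K$. Let $E/\Qp$ be finite, with ring of integers $\O$, uniformizer $\varpi$ and residue field $k$. We enlarge $E$ whenever convenient. In particular the finitely many components under discussion are geometrically irreducible, so their completed products are irreducible. We write $Z(M)$ for the top-dimensional cycle of a module $M$.

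The cyclotomic character $\eps$ has Hodge--Tate weight $-1$, and uniformizers correspond to geometric Frobenius elements. Fix $\bQp\cong\mathbb C$. An $m$-dimensional Galois representation is \emph{automorphic} if it is attached to a regular algebraic polarizable cuspidal $\Pi$, with local Weil--Deligne representations $\rec(\Pi_v\otimes|\det|^{(1-m)/2})$.

A \emph{base change} replaces a totally real field by a solvable totally real Galois extension. Finitely many completions can be prescribed \cite[Lemma 4.1.2]{CHT}. Unless we say otherwise, the extension is linearly disjoint from the field generated by $\zeta_{p^\infty}$ and the splitting fields of the residual representations in use. This can be tested on a finite subextension.

\section{Preliminaries in representation theory}\label{sec:rep}

\subsection{Parameters}
Let $K$ be a $p$-adic or totally real field. A \emph{parameter of rank $n$} over a ring $A$ is a continuous homomorphism $r$ of one of the following kinds.
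\begin{itemize}
\item[(U)] Here $\hG=\GL_n$, and $K'/K$ is quadratic \'etale with character $\delta$, a CM field in the global case. The map $r:\Gamma_K\to\GSp_{2n}(A)$ has multiplier $\eps^{1-n}\delta^n$ and permutes the two standard Lagrangians as $\Gamma_K$ permutes the two embeddings of $K'$. Equivalently, $r$ takes values in the group $\mathcal G_n$ of \cite{CHT}.
\item[(B)] Here $n$ is even, $G=\SO_{n+1}$, $\hG=\Sp_n$, and $r:\Gamma_K\to\GSp_n(A)$ has multiplier $\eps^{1-n}$.
\item[(C)] Here $n$ is odd, $G=\Sp_{n-1}$, $\hG=\SO_n$, and $r\otimes\eps^{(n-1)/2}$ takes values in $\SO_n(A)$.
\end{itemize}
In types (B) and (C) we put $K'=K$ and assume $p$ odd. Let $r^\flat$ be the underlying $n$-dimensional representation of $\Gamma_{K'}$. If $K'=K\times K$, a parameter is just an $n$-dimensional representation $r$. We then regard $r^\flat$ as the pair $(r,r^\vee\eps^{1-n})$ and read statements factor by factor.

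Let $K$ be $p$-adic. Via $\hG\to\GL_n$, a highest weight $\lambda$ gives integers $\lambda_{\kappa,1}\geq\dots\geq\lambda_{\kappa,n}$ for each $\kappa:K'\to\bQp$. We say that $r$ has \emph{weight $\lambda$} if $r^\flat$ is de Rham with Hodge--Tate weights $\lambda_{\kappa,i}+n-i$. Its $L$-parameter $\phi_r$ is $\WD(r^\flat)^{F\text{-ss}}\otimes|\cdot|^{(n-1)/2}$, viewed as a representation of $W_{K'}\times\mathrm{SL}_2$.

\subsection{$L$-packets}
Write $\phi^*$ for the (conjugate) dual of $\phi$, and $\phi^{ss}$ for the Weil group representation underlying its Weil--Deligne representation. For tempered $\phi$ let $\Pi(\phi)$ be the direct sum of the members of its $L$-packet for $G$, which may be empty. We use the following facts \cite{Art,Mok,KMSW,Moe,Mou}.
\begin{itemize}
\item[(L1)] If $\phi=\phi_+\oplus\phi_0\oplus\phi_+^*$, then $\Pi(\phi)$ is the normalized induction of $\rec^{-1}(\phi_+)\otimes\Pi(\phi_0)$. It is zero if $G$ has no such Levi subgroup.
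\item[(L2)] The parameter $\phi^{ss}$ is compatible with cuspidal support. In particular, if $\pi_+\otimes\pi_0$ occurs in a normalized Jacquet module of $\Pi(\phi)$, then $\rec(\pi_+)^{ss}\subset\phi^{ss}$.
\item[(L3)] The invariants of $\Pi(\phi)$ under a hyperspecial subgroup have dimension $1$ if $\phi$ is unramified, and vanish otherwise.
\end{itemize}
Together with the geometric lemma, (L1) and (L2) give:
\begin{itemize}
\item[(L4)] If in (L1) $\phi_+^{ss}$ is disjoint from $(\phi_0\oplus\phi_+^*)^{ss}$, then the part of the Jacquet module on which $\rec(\pi_+)^{ss}=\phi_+^{ss}$ is $\rec^{-1}(\phi_+)\otimes\Pi(\phi_0)$.
\end{itemize}

For any $\phi$, let $\phi_d$ be the sum of the irreducible summands that are isomorphic to their $*$-dual and have odd multiplicity, each taken once. It is zero if $K'$ is split. The \emph{class} of $\phi$ is the pair $(\phi_d,\phi|_{I_{K'}\times\mathrm{SL}_2})$. We have $\phi=\phi_+\oplus\phi_d\oplus\phi_+^*$, and the class determines the irreducible summands of $\phi_+$ up to duality and unramified twist. So every class contains tempered parameters, and by (L1) the restriction of $\Pi(\phi)$ to a compact open subgroup depends only on the class.

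\subsection{Big subgroups}
Let $H\subset\GL_m(k)$. A \emph{simple pair} $(h,\alpha)$ consists of $h\in H$ and a simple root $\alpha\neq\pm1$ of its characteristic polynomial. Let $\pr_{h,\alpha}$ be the eigenprojector. Varying a definition of \cite{CHT}, we call $H$ \emph{big} if
\begin{itemize}
\item[(a)] some element of $H$ has distinct eigenvalues;
\item[(b)] the projectors $\pr_{h,\alpha}$ span $\gl_m$;
\item[(c)] for each non-zero $[c]\in H^1(H,\gl_m)$, some simple pair has $\tr(\pr_{h,\alpha}c(h))\neq0$.
\end{itemize}
By (b), a big subgroup is absolutely irreducible.

\begin{lemma}\label{lem:monbig}
For $i=1,2$ let $B_i\subset S_{m_i}$ be such that any two distinct points lie in a cycle of length $d_i$ of some element of $B_i$. Suppose that $d_1,d_2,p$ are pairwise coprime, and let $\ell\neq p$ be a prime which is large in terms of $m_1m_2$. Consider a group of pairs of monomial matrices which contains $\mu_\ell^{m_1}\times\mu_\ell^{m_2}$ and maps onto $B_1\times B_2$. Its image $H$ in $\GL_{m_1m_2}(k)$ is big. We allow $m_2=1$.
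\end{lemma}

\begin{proof}
Condition (a) is clear. Take an element $(h_1,h_2)$ and cycles $c_i$ of $h_i$ of length $1$ or $d_i$. Then $c_1\times c_2$ is one cycle of length prime to $p$, so the eigenvalues on it are distinct. After scaling the coordinates in $c_1$ and $c_2$ by suitable $\ell$-th roots of unity, they give simple pairs. The span of all projectors is stable under the diagonal subgroup. Decomposing under that subgroup shows that it contains every $E_{ij}\otimes E_{i'j'}$, which is (b).

The diagonal subgroup is normal, has order prime to $p$, and fixes only diagonal matrices. So Shapiro's lemma identifies $H^1(H,\gl_{m_1m_2})$ with $\Hom(H_1,k)$ by $c\mapsto c(\cdot)_{11}$, where $H_1$ is the stabilizer of the first line. Given $h\in H_1$ with $c(h)_{11}\neq0$, scale as above to make its first eigenvalue simple. This gives (c).
\end{proof}

\begin{lemma}\label{lem:clbig}
Let $\hG$ be of type \textup{(B)} or \textup{(C)} and rank $m\geq5$. Let $H_2\subset\GL_{m_2}(k)$ be absolutely irreducible of order prime to $p$, with $m_2\leq2$. If the finite field $k_0$ is large enough, the image $H$ of $\hG(k_0)\times H_2$ in $\GL_{mm_2}$ is big and $H^1(H,\gl_{mm_2})=0$.
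\end{lemma}

\begin{proof}
The vanishing reduces to the case $m_2=1$. For large $k_0$, the cohomology is then the group of self-extensions of a Frobenius twist of the standard module of the algebraic group \cite{CPSK}. It vanishes because that module is simple.

Condition (a) is clear. For a hyperbolic pair $(v,w)$, take $h$ acting by $\alpha$ on $v$, by $\alpha^{-1}$ on $w$, and trivially on the orthogonal complement. Its projector is $v\otimes w$, and these span $\gl_m$. The rank one eigenprojectors of elements of $H_2$ span $\gl_{m_2}$. For general $\alpha$, the tensor products of these projectors come from simple pairs.
\end{proof}

\section{Galois deformation theory}\label{sec:def}

\subsection{Local deformation rings}\label{sec:locrings}
Let $K$ be $p$-adic. For $\tilde K/K$ finite Galois, $R_{\rbar}$ has a reduced $\O$-flat quotient whose $\bQp$-points are the lifts of weight $\lambda$ that become semi-stable over $\tilde K$. By \cite{Kis08,BG} it is equidimensional of dimension
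\[
1+\dim\hG+[K:\Qp]\dim\hG/\hB ,
\]
where $\hB$ is a Borel subgroup. Its generic fibre carries a family of Weil--Deligne representations and is formally smooth over their moduli stack. It is regular at $r$ if $\Hom(\WD(r^\flat),\WD(r^\flat)(1))=0$. The crystalline quotient is a union of components and has regular generic fibre.

The \emph{class} of a component $\cC$ is the class of the $L$-parameter at its geometric generic point. We set $m(\sigma,\cC)=\dim(\Pi(\phi)\otimes\sigma)^{U_0}$ for any tempered $\phi$ in this class. By (L2), for given $\lambda$ and $\sigma$ this is zero for all but finitely many $\cC$.

\begin{lemma}\label{lem:tempered}
If $r\in\cC(\bQp)$ and $\phi_r$ is tempered, then $r$ is a regular point and $\phi_r$ has the class of $\cC$.
\end{lemma}

\begin{proof}
Regularity follows from purity. Over the completed local ring at $r$, grade the Weil--Deligne representation by the complex absolute values of the Frobenius eigenvalues at $r$. The maps $N^i:\mathrm{gr}_i\to\mathrm{gr}_{-i}$ are isomorphisms at $r$, hence everywhere. So the $L$-parameter is determined by the Weil representations $\mathrm{gr}_i$, and the irreducible summands at the generic point specialize to those of $\phi_r$. This preserves the restriction to $I_{K'}\times\mathrm{SL}_2$. A pair of mutually dual summands contributes evenly to the multiplicity of a self-dual one, so $\phi_d$ is preserved too.
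\end{proof}

\subsection{Degenerating the residual parameter}
In type (U), call a subspace of $k^{2n}$ \emph{graded} if it is the sum of its intersections with the two Lagrangians. Call $\rbar$ \emph{monomial} if $k^{2n}$ is an orthogonal sum of graded planes permuted by $\Gamma_K$. Such a parameter is induced from a character of $(\mathcal K\otimes_KK')^\times$, for an \'etale $K$-algebra $\mathcal K$ of degree $n$. The multiplier prescribes the restriction of this character to $\mathcal K^\times$.

\begin{prop}\label{prop:degenerate}
In type \textup{(U)} it suffices to prove the conjecture for monomial $\rbar$.
\end{prop}

\begin{proof}
Take a composition series of a maximal isotropic graded subrepresentation of $\rbar$. It defines a cocharacter $\xi$ of $\hG$ for which $\rbar_0=\lim_{z\to0}\xi(z)\rbar\xi(z)^{-1}$ exists. The parameter $\rbar_0$ is an orthogonal sum of pieces $W$ or $W\oplus W^*$, with $W$ irreducible as a graded representation. An irreducible mod $p$ representation of $\Gamma_{K'}$ becomes a sum of distinct characters over an unramified extension. So $W$ is a sum of graded lines permuted by $\Gamma_K$, and the pairing matches lines with lines. Hence $\rbar_0$ is monomial.

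We transfer the conjecture from $\rbar_0$ to $\rbar$ by a graded version of the algebraization in \cite{WE}. Choose finitely many topological generators of $\Gamma_K$ and a basis in which $\xi$ is diagonal. Let $P_0$ and $P_1$ be the power series rings in the matrix entries of the generators, centred at $\rbar_0$ and $\rbar$. Conjugation by $\xi$ gives each variable of $P_0$ a weight. Let $P\subset P_0$ be the ring of finite sums of homogeneous power series. It is finitely generated over its weight zero part, which is a complete noetherian local ring.

The variables of weight $\leq0$ vanish at $\rbar$, so homogeneous series converge in $P_1$. Thus $P_0$ and $P_1$ are the completions of the excellent ring $P$ at two maximal ideals, the first of which contains every proper homogeneous ideal. The same homogeneous elements of $P$ cut out $R_{\rbar_0}$ and $R_{\rbar}$.

The union $Y_0$ of the components for $\rbar_0$ of a given weight and class is $\xi$-stable, so it comes from a homogeneous ideal of $P$. That ideal defines a reduced $\O$-flat subscheme $Y_1\subset\Spec R_{\rbar}$. If $r$ lifts $\rbar$ and $|z|<1$ is close to $1$, then $\xi(z)r\xi(z)^{-1}$ lifts $\rbar_0$. By homogeneity it lies on $Y_0$ exactly when $r$ lies on $Y_1$. Whether a lift lies on a component of given weight and class can be read from its characteristic zero deformation ring, so depends only on its conjugacy class. Therefore $Y_1$ is the corresponding union for $\rbar$.

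It follows that the cycles $Z(\lambda,\sigma)$ for $\rbar_0$ and $\rbar$ are flat pullbacks of one cycle on $\Spec P$ supported on homogeneous primes. On such cycles, pullback to $P_0$ is injective and detects effectivity. Finally, every $a$ is the reduction of a virtual smooth representation $\sigma_a$, by Brauer's theorem, so necessarily $Z_a=Z(0,\sigma_a)$. The conjecture thus consists of linear relations and inequalities among the $Z(\lambda,\sigma)$, and these pass from $\rbar_0$ to $\rbar$.
\end{proof}

\subsection{Global deformation problems}
Let $\rhobar$ be a parameter of rank $m$ over a totally real field $F$, with $\rhobar^\flat$ absolutely irreducible. The \emph{deformation ring} of a lifting problem is the closed subring of its lifting ring generated by the traces of $\rho^\flat$. The lifting ring is a power series ring over it in $\dim\hG$ variables. In type (U) this holds also for $p=2$: the variables record a basis up to scalars and a scaling of the pairing.

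Let $\cC=(\cC_v)_{v\mid p}$ be a tuple of components and $\tilde F/F$ a finite Galois extension. Let $R(\cC,\tilde F)$ be the deformation ring of the lifts that lie on $\cC$ and become unramified outside $p$ over $\tilde F$.

\begin{definition}
The ring $R(\cC,\tilde F)$ is \emph{automorphic} if it is finite over $\O$, its generic fibre is reduced, and $\rho^\flat$ is automorphic at each of its $\bQp$-points. The tuple $\cC$ has the \emph{lifting property} if this holds for all $\tilde F$.
\end{definition}

\begin{lemma}\label{lem:descent}
Let $\rho\mapsto\rho_1$ be one of the following operations, and suppose that $\rhobar_1^\flat$ is absolutely irreducible:
\begin{enumerate}
\item restriction to a solvable totally real Galois extension;
\item passage from type \textup{(B)} or \textup{(C)} to type \textup{(U)}, by restricting $\rho^\flat$ to a CM quadratic extension;
\item $\rho_1^\flat=\rho^\flat\otimes\Ind_L^{F'}\theta$, where $\theta$ is an algebraic character of a CM field $L$, and $L/F'$ becomes abelian over a solvable totally real Galois extension on which $\rhobar_1^\flat$ stays absolutely irreducible.
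\end{enumerate}
In regular weight, $\rho$ is automorphic if and only if $\rho_1$ is. If the operation induces a map $R(\cC_1,\tilde F_1)\to R(\cC,\tilde F)$ whose source is automorphic, then its target is automorphic.
\end{lemma}

\begin{proof}
The first claim is solvable base change, induction and descent; see \cite{AC} and \cite[Lemmas 2.2.2, 2.2.4]{BLGGT}. Modulo the maximal ideal of the source, the universal $\rho$ has finite image, so its traces are algebraic over $k$. Hence the map is finite. At a point of characteristic zero the operation is injective on $H^1$ of the adjoint representation, so the tangent space of the target vanishes.
\end{proof}

\begin{definition}
The parameter $\rhobar$ is \emph{good} if:
\begin{itemize}
\item $H=\rhobar^\flat(\Gamma_{F'(\zeta_{p^\infty})})$ is big;
\item in type (C), complex conjugations have eigenspaces of dimensions $(m\pm1)/2$;
\item in type (U) with $p$ odd, $\zeta_p\notin F'$;
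\item if $p=2$, then $H=\rhobar^\flat(\Gamma_{F'})$, and for each complex conjugation $c$ the symmetric form $\langle x,\rhobar(c)y\rangle$ on $\rhobar^\flat$ is not alternating.
\end{itemize}
\end{definition}

For good $\rhobar$, the lifting ring at a real place is formally smooth of relative dimension $\dim\hB$. In type (U) it parametrizes symmetric forms.

\section{Irreducible components of semi-stable deformation rings}\label{sec:local}

In this section $G=\GL_n$.

\subsection{The Fargues--Fontaine curve with coefficients}
Let $X$ be the base change to $E$ of the schematic Fargues--Fontaine curve of $\mathbb C_p^\flat$. We use the following facts from \cite{FF}.
\begin{itemize}
\item $X$ is a Dedekind scheme, $H^0(X,\O_X)=E$, and proper open subsets are affine.
\item Line bundles of non-negative degree have no $H^1$. A bundle of degree zero is trivial if and only if it has no $H^1$. Every bundle is a sum of line bundles after enlarging $E$.
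\item Global sections of coherent sheaves are Banach spaces, functorially and compatibly with products.
\item The residue field $C_x$ at a closed point is an untilt of $\mathbb C_p^\flat$. So its own residue field is $\overline{\mathbb F}_p$ and its value group is $p^{\Q}$.
\end{itemize}

An \emph{interval} is the affinoid algebra $A$ of a subdomain of the closed unit disc, with coordinate $s$, which contains $0$ and $1$ and is geometrically the complement of finitely many open discs. It is an integral domain, and intervals can be intersected.

\begin{lemma}\label{lem:avoid}
For $s_0\in C_x\smallsetminus\{0,1\}$ there is an interval $A$ such that $s-s_0$ is a unit in $C_x\ctimes_EA$.
\end{lemma}

\begin{proof}
Put $w=s(s-1)$ and $w_0=w(s_0)$. There are $b\geq1$ and $c\in E^\times$ with $|w_0^b-c|<|c|$. The inequality $|w^b-c|\geq|c|$ defines an interval. On it $w^b-w_0^b=(w^b-c)-(w_0^b-c)$ is a unit, and $s-s_0$ divides this element.
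\end{proof}

For a coherent sheaf $\cF$ and an affine open $U\subset X$, put $\cF_A(U)=\varinjlim_ZH^0(X,\cF(Z))\ctimes_EA$, where $Z$ runs over effective divisors outside $U$. This is exact in $\cF$, because $H^1(\cF(Z))=0$ for large $Z$ and $\ctimes_EA$ is exact. It follows that $\O_{X,A}$ is a flat quasi-coherent algebra and that $\cF_A=\cF\otimes\O_{X,A}$. Let $X_A$ be its relative spectrum. If $H^1(X,\cF)=0$, the \v Cech complex for the complements of two points gives
\begin{equation}\label{eq:coh}
H^0(X_A,\cF)=H^0(X,\cF)\ctimes_EA,\qquad H^1(X_A,\cF)=0 .
\end{equation}

The fibre of $X_A$ over $x$ is $\Spec C_x\ctimes_EA$. By Lemma~\ref{lem:avoid} we can therefore choose $A$ so that $X_A\to X\times\mathbb A^1$ misses any given finite set of closed points and of fibres $X\times\{c\}$ away from $s=0,1$.

\subsection{Flags in the trivial bundle}
\begin{prop}\label{prop:flags}
Let $\cF^0_\bullet$ and $\cF^1_\bullet$ be full flags of subbundles of $\O_X^n$ with the same graded pieces $\cM_1,\dots,\cM_n$. For some interval $A$ there is a full flag in $\O_{X_A}^n$, with graded pieces $\cM_i$, whose fibres at $s=0,1$ are isomorphic to the given flagged bundles.
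\end{prop}

\begin{proof}
For $i<n$ put $\cN_i=(\cM_1\otimes\dots\otimes\cM_i)^{-1}$. For a flag $\cF_\bullet$, let $q_i,p_i\in H^0(\cN_i)$ be the Pl\"ucker coordinates of $\cF_i$ indexed by $\{1,\dots,i\}$ and $\{1,\dots,i-1,i+1\}$.

After translating by $\GL_n(E)$ we may assume that no two $q_i$ have a common zero. Indeed, the bad pairs $(x,g)\in X\times\GL_n$ have codimension at least $2$, since distinct Schubert divisors meet in codimension $2$. Specialize the entries of $g$ to $E$ one at a time, avoiding the finitely many values for which a whole component of the bad locus lies in the hyperplane. The codimension stays at least $2$, so in the end the bad locus in $X$ is empty.

Conversely, let $Y$ be a scheme with line bundles $\cN_i$ generated by sections $p_i,q_i$, and suppose that the zero loci of the $q_i$ are disjoint. On the open set $Y_i$ where all $q_j$ with $j\neq i$ are invertible, take $\O^n$ with the standard flag, except that its $i$-th step is
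\[
\langle e_1,\dots,e_{i-1},\,q_ie_i+p_ie_{i+1}\rangle .
\]
Put $u_i=1+(p_i/q_i)E_{i+1,i}$, and glue over $Y_i\cap Y_j$ by $u_ju_i^{-1}$. The gluing matrices are lower unipotent. So the resulting flagged bundle is an iterated extension of copies of $\O_Y$, and $\det\cF_i=\cN_i^{-1}$. The construction commutes with base change.

Applied to the coordinates of a flag on $X$ as above, it recovers that flag. This is because the locus in the flag variety where all $q_j$ with $j\neq i$ are non-zero is the product of the line $(q_i:p_i)$ and the unipotent radical of the $i$-th lower minimal parabolic.

Now interpolate $p_i$ and $q_i$ linearly in $s$. Let $f(s)=(1-s)f_0+sf_1$ be one of the pairs $(p_i,q_i)$ or $(q_i,q_j)$. The sections $f_0,f_1$ of a rank two bundle vanish nowhere. If $f_0\wedge f_1\neq0$, then $f$ has finitely many zeros on $X\times\mathbb A^1$. Otherwise $f_1\in E^\times f_0$, and $f$ vanishes on at most one fibre. So the construction applies on $X_A$ for a suitable $A$. The bundle it produces is trivial by \eqref{eq:coh}.
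\end{proof}

\subsection{Families of semi-stable representations}
\begin{prop}\label{prop:connect}
Let $r_0,r_1:\Gamma_K\to\GL_n(E)$ be semi-stable, with the same Hodge--Tate weights and the same $(\varphi,N)$-module $D$. After finite extensions of $K$ and $E$, they are joined by a chain of continuous representations $\Gamma_K\to\GL_n(A)$ over intervals, all of whose specializations are semi-stable with these weights and this $(\varphi,N)$-module.
\end{prop}

\begin{proof}
Twist so that the filtration jumps are $-a_1\leq\dots\leq-a_n\leq0$ at each embedding. Let $\cE$ be the $\Gamma_K$-equivariant bundle on $X$ attached to $D$. A basis of $D_K$ identifies its completion at infinity with $B^n$, where $B=B^+_{\mathrm{dR}}\otimes_{\Qp}E$. We regard $a_i$ as a divisor at infinity and put $t^a=\operatorname{diag}(t^{a_i})$. Let $B_h=B/t^h$, with $h$ larger than all $a_i$.

For $g\in\GL_n(B_h)$, let $\cV_g\subset\cE$ be the modification with lattice $gt^aB^n$. It has degree zero. If $g\in\GL_n(K_1\otimes E)$ with $K_1/K$ finite, then $g$ defines a filtration on $D_{K_1}$. This filtration is admissible exactly when $\cV_g$ is trivial, and the Galois representation is then $H^0(\cV_g)$ \cite[Chapter 10]{FF}. Let $g_0,g_1$ correspond to $r_0,r_1$. Since $\cE$ contains a trivial bundle of full rank, $H^1(\cE)=0$.

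\emph{Step 1: perturbation.} For $A=E$ or an interval, call $g\in\GL_n(B_h\ctimes A)$ \emph{admissible} if the map
\[
\Theta_g:H^0(\cE)\ctimes A\longrightarrow(B^n/t^aB^n)\ctimes A,\qquad y\mapsto g^{-1}y,
\]
is surjective with kernel free of rank $n$. For $A=E$ this says that $\cV_g$ is trivial. The target is orthonormalizable, so for admissible $g$ the map splits. Thus $(\pi,\Theta_g)$ is an isomorphism of Banach modules for some $\pi$ with values in $A^n$. Hence admissibility is open in $g$ and is preserved by specialization.

On admissible elements of $\GL_n(B_h)$, consider the equivalence relation generated by $g(0)\sim g(1)$ for admissible families $g$. Short line segments show that its classes are open. If $b$ stabilizes $t^aB^n$, then $g\sim gb$: use $g(1-s+sb)$ and Lemma~\ref{lem:avoid}.

\emph{Step 2: there is only one class.} Write $\cE=\bigoplus\cL_i$ with $\deg\cL_1\geq\dots\geq\deg\cL_n$, and put $\cE_i=\cL_1\oplus\dots\oplus\cL_i$. By openness it is enough to connect two elements $g$ for which each $g^{-1}\cE_i$ is complementary at infinity to $\langle e_{i+1},\dots,e_n\rangle$. Lower triangular matrices stabilize $t^aB^n$. So for such $g$ there is a basis $(f_i)$ of $B^n$, adapted to $\cE_\bullet$, for which the $t^{a_i}f_i$ span the lattice of $\cV_g$. Therefore the flag $\cF_i=\cV_g\cap\cE_i$ has graded pieces $\cL_i(-a_i)$, and $\cE=\sum_i\cF_i(a_i)$.

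Join the two flags by a flag $\cF_\bullet$ in $\cV=\O_{X_A}^n$, using Proposition~\ref{prop:flags}, and put $\cE'=\sum_i\cF_i(a_i)$. This bundle has a flag with graded pieces $\cL_i$. By \eqref{eq:coh} and the ordering of the degrees it splits, so $\cE'\cong\cE$ on $X_A$. At $s=0,1$ this isomorphism differs from the given ones by triangular automorphisms $b_0,b_1$ of $\cE$. Correct it by $(1-s)b_0+sb_1$, which is invertible after shrinking $A$.

Choose a basis of $\cV$ near infinity adapted to $\cF_\bullet$, and divide its $i$-th vector by a local equation of $a_i$. This gives $g\in\GL_n(B_h\ctimes A)$ defining $\cV\subset\cE$. It is admissible by \eqref{eq:coh}, and its endpoints define the two given lattices.

\emph{Step 3: the Galois action.} Join $g_0$ to $g_1$ by a chain of admissible families. The field $\overline K$ is dense in $B^+_{\mathrm{dR}}/t^h$ \cite{Col}. So we can approximate the families and the intermediate points by matrices over $K_1\otimes A$ and $K_1\otimes E$, for one finite extension $K_1/K$. Small corrections linear in $s$ make the endpoints match exactly. By Step 1 the new families $g$ are admissible. Now $\ker\Theta_g$ is a free $A$-module of rank $n$ with a continuous action of $\Gamma_{K_1}$, and it has the required specializations. Finally, a change of basis $b$ is realized by conjugating by $1-s+sb$.
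\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume that $\rbar$ is trivial and $\cC$ is semi-stable. Let $q=p^f$ be the order of the residue field of $K$. By flatness over the moduli of Weil--Deligne representations, the generic point of $\cC$ gives a sum of Steinberg blocks with algebraically independent unramified twists $\beta_j$. By Baire's theorem there is a closed point $r_1$ of $\cC[1/p]$ of this shape with no ratio $\beta_j/\beta_{j'}$ in $q^{\Z}\mu_\infty$. Over every finite extension, a lift with the $(\varphi,N)$-module of $r_1$ is a regular point, so lies on a unique component.

Let $\alpha_1,\dots,\alpha_n$ be the eigenvalues of $\varphi^f$. Let $\bar h\in\Q^n$ be the average over all embeddings of the ordered Hodge--Tate weights. The Newton polygon lies above the Hodge polygon, so $(v_p(\alpha_i)/f)_i$ is a convex combination $\sum_{w\in S_n}c_w\,w\bar h$ with rational $c_w$. Extend $K$ by a degree that clears the denominators. For each embedding of the old field, permute the weights by $w$ at a proportion $c_w$ of its extensions. This makes each eigenline of $\varphi^f$ weakly admissible. After a further extension, the sum of the resulting characters is a diagonal point $x$ with the same $\varphi$ and weights as $r_1$.

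The pair $(\varphi,0)$ lies in the closure of the orbit of $(\varphi,N)$. By flatness and going down, some component through $x$ contains a closed point $r_0$ with the $(\varphi,N)$-module of $r_1$.

Apply Proposition~\ref{prop:connect} to $r_0,r_1$, and extend $K$ until all the families are trivial modulo $\varpi A^\circ$. Each then defines a map from the semi-stable lifting ring to the domain $A$, so lies on one component. By uniqueness this is the same component throughout the chain. It contains $x$ and the image of $\cC$, and it is crystalline if $N=0$.
\end{proof}

\section{The patching argument}\label{sec:patch}

Throughout this section $\rhobar$ is good and unramified outside $p$. In type (U) this includes that $F'/F$ is unramified at the finite places outside $p$.

\subsection{Auxiliary primes}
If $p=2$, let $\zeta$ generate $\mu_{2^\infty}(F')$. Choose $v_1\nmid p$ split in $F'(\zeta_p)$ such that $\rhobar^\flat(\Frob_{v_1})$ has distinct eigenvalues. If $p=2$, we also require that $\zeta$ is not a square modulo $v_1$. Every lift at $v_1$ is a sum of characters. So the lifting ring $R_{v_1}$ is a power series ring in $\dim\hG$ variables over $\O[\Delta_1]$, where $\Delta_1$ is the $p$-part of the finite split torus at $v_1$. Put $T=\{v\mid p\}\cup\{v_1\}$.

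For odd $p$, let $\Rloc$ be the completed tensor product of the lifting rings $R_v$ for $v\in T$. For $p=2$, the character $\det\rho^\flat\cdot\eps^{m(m-1)/2}$ of $F_v'^\times$ is trivial on $F_v^\times$, so has the form $\omega_v(y/\bar y)$. By reciprocity the element
\[
s=\prod_{v\in T}\omega_v(\zeta)-1
\]
vanishes on lifts unramified outside $T$. We let $\Rloc$ be the quotient of the tensor product by $s$. The choice of $v_1$ makes $s$ non-zero in the cotangent space. Since $\O[\Delta_1]$ is free over $\O[\langle\zeta\rangle]$, the ring $\Rloc$ is in all cases flat over $\hat\bigotimes_{v\mid p}R_v$, with formally smooth generic fibre.

A \emph{Taylor--Wiles place of level $\nu$} is a place $v\notin T$ split in $F'(\zeta_{p^{2\nu}})$, together with a simple eigenvalue $\alpha_v\neq\pm1$ of $\rhobar^\flat(\Frob_v)$. Any lift at $v$ splits off a character $\chi_v$ lifting $\alpha_v$, and in types (B) and (C) also its dual. We require that the remaining summand is unramified, and that $\chi_v$ factors on inertia through $\Delta_v=k(v)^\times/p^\nu$. We take $\nu$ large, so that $\zeta$ is trivial in $\Delta_v$ and $s$ still vanishes.

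For a set $Q$ of such places put $\Delta_Q=\prod_{v\in Q}\Delta_v$. Let $R_Q$ be the deformation ring with these conditions and no ramification outside $T\cup Q$, and put $R=R_\emptyset$. Let $R_Q^\square$ classify a lift together with an element of the formal group of $\hG$ for each $v\in T$. It is an $\Rloc$-algebra, and a power series ring over $R_Q$ in $j=(|T|+1)\dim\hG$ variables.

For a tuple $\cC$, a suffix $(\cC)$ denotes the corresponding quotient of an $\Rloc$-algebra. Put $\gamma=\dim\hG-[F:\Q]\dim\hG/\hB$. Then
\begin{equation}\label{eq:dim}
\dim\Rloc(\cC)+\gamma=1+j .
\end{equation}
Put $e=1$ if $p=2$ and $\sqrt{-1}\notin F'$, and $e=0$ otherwise.

\begin{prop}\label{prop:present}
There are integers $b,q$ and, for each large $\nu$, a set $Q_\nu$ of $q$ Taylor--Wiles places of level $\nu$, such that:
\begin{enumerate}
\item $R_Q^\square\cong\Rloc[\Delta_Q][[x_1,\dots,x_{\gamma+b}]]/(f_1,\dots,f_b)$ for $Q=\emptyset$ and $Q=Q_\nu$;
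\item $R^\square_{Q_\nu}$ is topologically generated over $\Rloc$ by $\gamma+q+e$ elements.
\end{enumerate}
\end{prop}

\begin{proof}
The trace form makes $\hg$ self-dual. Let $H_Q\subset H^1(F,\hg(1))$ be the dual Selmer group. It consists of the classes $c$ that are unramified outside $T$, trivial at the real places, and satisfy $\tr(\pr_{\Frob_v,\alpha_v}c(\Frob_v))=0$ for $v\in Q$. Put $h^0=\dim H^0(F,\hg(1))$. This is $1$ if $p=2$ and $0$ otherwise.

In the Greenberg--Wiles formula, a place of $Q$ contributes $1$ and a real place contributes $-\dim\hG/\hB$. So the tangent space of $R_Q^\square$ relative to $\Rloc$ has dimension
\[
\gamma+|Q|+\dim H_Q-h^0 .
\]
The conditions at the real places are formally smooth. Those at $Q$ are formally smooth over $\O[\Delta_Q]$, with the unramified classes as relative tangent space. The usual obstruction calculation with Poitou--Tate duality (cf.\ \cite[\S2.2]{CHT}, \cite[\S4]{KW}, \cite[\S2]{Tho}) therefore presents $R_Q^\square$ over $(\hat\bigotimes_TR_v)[\Delta_Q]$ with $\gamma+\dim H_\emptyset-h^0$ generators and $\dim H_\emptyset$ relations. If $p=2$, then $s$ is a relation outside the square of the maximal ideal, so it can be taken as one of these. This proves (1), with $b=\dim H_\emptyset-h^0$.

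Suppose that $c\in H_\emptyset$ has non-zero restriction to $F'(\zeta_{p^\infty})$. Then some $g\in\Gamma_{F'(\zeta_{p^\infty})}$ gives a simple pair with $\tr(\pr_{g,\alpha}c(g))\neq0$. This follows from (b) if the restriction is non-zero on the kernel of $\rhobar$, and from (c) otherwise. By Chebotarev's theorem we can choose $Q_\nu$, of size $q=\dim H_\emptyset$, so that $H_{Q_\nu}$ consists of scalar classes inflated from $\Gal(F'(\zeta_{p^\infty})/F)$.

For odd $p$ there are no such non-zero classes. For $p=2$ they are the homomorphisms from this group to $k$, which form a space of dimension $2+e$. Let $J$ be the matrix of the symmetric form at a real place. The identity matrix is a coboundary there only if $J=Y+{}^tY$ for some $Y$, and $J$ is not alternating. So the real places impose a non-trivial condition, and $\dim H_{Q_\nu}\leq1+e$. This proves (2).
\end{proof}

\begin{corollary}\label{cor:exist}
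If $\cC$ has the lifting property, then it carries an automorphic lift of $\rhobar$ which is potentially unramified outside $p$.
\end{corollary}

\begin{proof}
The ring $R(\cC)$ is finite over $\O$. By (1) and \eqref{eq:dim} it has dimension at least $1$.
\end{proof}

\subsection{Automorphic forms}
Let $\bG/F$ be a group of the type of $\rhobar$ which is compact at infinity and unramified outside $p$. In types (B) and (C) we assume it split at all finite places. For a compact open $U$ and a finitely generated $\O$-module $W$ with a continuous action of $U_p$, put
\[
S(U,W)=\{f:\bG(F)\backslash\bG(\mathbb A_F^\infty)\to W\mid f(gu)=u_p^{-1}f(g)\}.
\]
Let $\m$ be the ideal attached to $\rhobar$ in the spherical Hecke algebra at the places split in $F'$. Since $\rhobar^\flat$ is irreducible, only cuspidal Arthur parameters contribute at $\m$, and for these the multiplicity formula imposes no condition. By \cite{KMSW,Tai} and the temperedness and local-global compatibility theorems of \cite{Car},
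\begin{equation}\label{eq:spectrum}
\varinjlim_US(U,V_\lambda)_\m\otimes\bQp\cong\bigoplus_\rho\ {\bigotimes_v}'\,\Pi(\phi_{\rho_v}),
\end{equation}
where $\rho$ runs over the automorphic deformations of $\rhobar$ of weight $\lambda$.

Take $U_v$ hyperspecial outside $T\cup Q$ and pro-$v_1$ Iwahori at $v_1$. At $v\in Q$, take the parahoric subgroup attached to the stabilizer of a line (isotropic in types (B) and (C)), and let $U_v$ be the kernel of its map to $\Delta_v$. At these places consider the operators $[U_vtU_v]$, where $t$ is central in the Levi subgroup and contracts the lower unipotent radical. They compute the action of $t$ on a Jacquet module. Let $M_Q(W)$ be the localization of $S(U,W)_\m$ at the eigenvalues corresponding to the $\alpha_v$ and to one ordering of the Frobenius eigenvalues at $v_1$.

Arithmetic stabilizers embed in $U_{v_1}$, so have order prime to $p$. Thus $M_Q$ is exact. Moreover $M_Q(W)$ is free over $\O[\Delta_Q]$ if $W$ is $\O$-free, and over $k[\Delta_Q]$ if $\varpi W=0$.

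In \eqref{eq:spectrum}, the place $v_1$ contributes a line for each $\rho$. By (L3) and (L4), a place $v\in Q$ contributes a line, on which $\Delta_v$ acts by $\chi_v$, if $\rho$ satisfies our local condition. Otherwise it contributes zero. Hence $R_Q$ acts on $M_Q(W)$, compatibly with $\Delta_Q$. For $W$ a locally algebraic lattice, the $\Delta_Q$-coinvariants of $M_Q(W)[1/p]$ are isomorphic to $M_\emptyset(W)[1/p]$.

\subsection{Patching}
Let $\Sinf$ be the power series ring in the $j$ framing variables over $\O[[\Z_p^q]]$, with augmentation ideal $\fa$. Patch the rings $R_{Q_\nu}^\square$ and the framed modules $M_{Q_\nu}(W)$ along a fixed non-principal ultrafilter, as in \cite[\S4]{Tung}. The presentations in Proposition~\ref{prop:present}(1) converge to a presentation of an $\Sinf$-algebra $\Rinf$ with $\Rinf/\fa=R$. By part (2), all but $e$ of the relations can be used to eliminate variables:
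\begin{equation}\label{eq:Rinf}
\Rinf\cong\Rloc[[x_1,\dots,x_{\gamma+q+e}]]/(f_1,\dots,f_e).
\end{equation}
We obtain $\Rinf$-modules $\Minf(W)$, functorial and exact in $W$. They are finite free over $\Sinf$ for lattices $W$, and over $\Sinf/\varpi$ when $\varpi W=0$.

Let $W$ be a lattice in $\bigotimes_{v\mid p}V_{\lambda_v}\otimes\sigma_v$. Then $(\Minf(W)/\fa)[1/p]\cong M_\emptyset(W)[1/p]$, and $\Rinf$ acts through a potentially semi-stable quotient $\Rinf(\lambda)$ of weight $\lambda$. We take this quotient large enough to include any given $\cC$. By \eqref{eq:dim} and \eqref{eq:Rinf}, all its components have dimension at least $\dim\Sinf$, with equality if $e=0$.

\begin{prop}\label{prop:rank}
Let $\cC$ have weight $\lambda$, and let $Y$ be an irreducible component of $\Spec\Rinf(\cC)$. Assume one of the following:
\begin{enumerate}
\item $\cC$ has the lifting property;
\item $e=0$, and $Y$ either contains an automorphic point of $\Spec R$ or lies in the support of some $\Minf(W)$.
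\end{enumerate}
Then $Y$ is finite and surjective over $\Spec\Sinf$. It contains an automorphic point $\rho$ of $\Spec R$, and $\Rinf(\lambda)$ is regular there. If $M$ is a direct summand of $\Minf(W)$, its generic rank on $Y$ is the dimension of the $\rho$-eigenspace of $(M/\fa)[1/p]$. For $M=\Minf(W)$ this is $\prod_vm(\sigma_v,\cC_v)$.
\end{prop}

\begin{proof}
In case (1), $\Rinf(\cC)$ is finite over $\Sinf$ by Nakayama's lemma. So $Y$ surjects onto $\Spec\Sinf$ and has a point $\rho$ of characteristic zero above $\fa$, which is automorphic. By Lemma~\ref{lem:tempered}, $\rho$ lies on no other tuple. As $R(\cC)[1/p]$ is reduced, $\fa$ generates the maximal ideal at $\rho$. Hence the local ring is regular.

In case (2), a component in a support is finite and surjective over $\Spec\Sinf$, so it contains an automorphic point. Such a point is regular by Lemma~\ref{lem:tempered} and \eqref{eq:Rinf}.

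In both cases $M$ is maximal Cohen--Macaulay at $\rho$, hence free there. Its rank is given by \eqref{eq:spectrum} and Lemma~\ref{lem:tempered}. In case (2), applying this to a group which is quasi-split at the finite places, or to the given $W$, shows that $Y$ lies in a support and so is finite over $\Sinf$. We only use case (2) when such a group exists.
\end{proof}

\section{Patching and automorphy lifting}\label{sec:raise}

In this section $\rhobar$ is a good parameter of type (U). Call it \emph{split} if:
\begin{itemize}
\item $F'/F$ is unramified at all finite places and split above $p$;
\item $\rhobar^\flat$ is unramified outside $p$ and trivial above $p$;
\item $e=0$.
\end{itemize}
A base change achieves this without changing $H$. For $p=2$ we first pass to the maximal totally real subfield of $F'(\sqrt{-1})$. For split $\rhobar$ we take $\bG$ to be the unitary group of $\sum x_i\bar y_i$, which is quasi-split at all finite places.

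\subsection{Level raising at $p$}
For a tuple $\cC$, let $Y(\cC)$ be the part of $\Spec\Rinf(\cC)$ which is unramified at $v_1$. It is an irreducible component as soon as it has a point of characteristic zero.

\begin{lemma}\label{lem:minimal}
Let $\rhobar$ be split. If $Y(\cC)$ is a component of the support of some $\Minf(W)$, then $R(\cC,F)$ is automorphic. If $\cC$ carries an automorphic lift which is potentially unramified outside $p$, then $\cC$ has the lifting property.
\end{lemma}

\begin{proof}
The scheme $\Spec R(\cC,F)$ lies in the support of $\Minf(W)/\fa$. So it is finite over $\O$, and its $\bQp$-points are automorphic. At each of them $\Minf(W)$ is free and non-zero. The local ring of $R(\cC,F)$ therefore acts faithfully on a semisimple module, so it is a field. For the second claim, given $\tilde F$, remove the ramification outside $p$ by a base change split at $p$. Then apply Proposition~\ref{prop:rank}(2) and Lemma~\ref{lem:descent}.
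\end{proof}

\begin{prop}\label{prop:raise}
Let $\rhobar$ be split, and let $x=(x_v)_{v\mid p}$ be diagonal points. Suppose that the tuple of crystalline components through $x$ carries an automorphic lift which is potentially unramified outside $p$. Then every tuple of semi-stable components through $x$ has the lifting property.
\end{prop}

\begin{proof}
As in Lemma~\ref{lem:minimal}, we may assume that the given lift is unramified outside $p$. Choose a closed point $z$ of $\Spec\Rinf(\lambda)[1/p]$ above $x$ and unramified at $v_1$. Let $M$ be the patched module of weight $\lambda$ and Iwahori level at $p$, with $p$ inverted. We must show that every branch through $z$ lies in the support of $M$. The crystalline branch does.

\emph{Step 1: duality.} Complex conjugation is an automorphism of $\bG$, equal to $g\mapsto{}^tg^{-1}$ at the split places. Using the contravariant form on $V_\lambda$, put
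\[
\langle f,f'\rangle=\int(f(g),f'(\bar g))\,dg ,
\]
where $U$ has volume $1$. The adjoint of $g\in\GL_m(F_v)$ is ${}^tg$. So the spherical and diamond operators are self-adjoint.

If $t$ contracts the lower unipotent part $\bar N_1$ of $U_v$, then $[U_vtU_v]f$ is a fixed multiple of the $\bar N_1$-average of $tf$. Since ${}^t\bar N_1\subset U_v$ and ${}^tt=t$, this operator is self-adjoint. At $v\mid p$ the finite generators $T_s$ of the Iwahori--Hecke algebra are self-adjoint too, because $T_s+1$ is a multiple of the average over a transpose-stable subgroup $\GL_2(\O_{F_v})$.

The pairing between the levels $U$ and ${}^tU$ is perfect. Averaging identifies these two spaces, by the theorem of Howlett--Lehrer \cite{HL} that Harish-Chandra restriction does not depend on the parabolic subgroup. Both statements hold up to a power of $p$ which comes only from the places above $p$, and so is independent of $Q$. The $\O[\Delta_Q]$-bilinear pairings $\sum_\delta\langle\delta f,f'\rangle\delta^{-1}$ therefore patch to a perfect $\Sinf[1/p]$-bilinear pairing on $M$. For it $\Rinf$, the $T_s$ and the antidominant Bernstein elements $\theta_{v,1},\dots,\theta_{v,m}$ are self-adjoint.

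\emph{Step 2: the local structure at $z$.} Let $\hat R$ and $\hat M$ be the completions of $\Rinf(\lambda)[1/p]$ and $M$ at $z$. The Frobenius eigenvalues of $x_v$ are distinct, so they lift to elements $\alpha_{v,i}\in\hat R$. Let $I$ be the set of triples $\eta=(v,i,i')$ for which $X_\eta=\alpha_{v,i}-q_v\alpha_{v,i'}$ vanishes at $z$, where $q_v=\#k(v)$. These triples link the eigenvalues into disjoint chains. Formal smoothness over the moduli of Weil--Deligne representations shows that $\hat R$ is a power series ring over
\[
E[[X_\eta,Y_\eta:\eta\in I]]/(X_\eta Y_\eta:\eta\in I),
\]
where the $Y_\eta$ are the entries of $N$. Its branches are indexed by subsets $J\subset I$: on the branch $J$, we have $X_\eta=0$ for $\eta\in J$ and $Y_\eta=0$ for $\eta\notin J$. The module $\hat M$ is maximal Cohen--Macaulay, so its support is a union of branches.

By local-global compatibility at finite level, we can normalize the $\theta_{v,a}$ so that their symmetric functions act as those of the $\alpha_{v,i}$. So $\hat M$ is an orthogonal sum of eigenspaces $M_w$, indexed by the orderings $w$ of the eigenvalues. Fix a $w$ which lists each chain consecutively, in the order in which it occurs in the Jacquet module of a Steinberg representation.

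We claim that $M_w$ has rank one on each branch in the support. At the geometric generic point of that branch, the simple constituents of $\hat M$ as a Hecke module are constituents of one regular principal series. By \cite{Zel}, the exponent $w$ occurs only in the generic constituent, and occurs there once. The same is true of the sign character of the finite Hecke algebra. So $M_w$ has the same rank as the sign-isotypic part of $M$. This rank is $1$ by Proposition~\ref{prop:rank}, applied with each $\sigma_v$ the finite Steinberg representation.

\emph{Step 3: parity.} Suppose that the branch $J$ is in the support and $J\cup\{\eta\}$ is not. Localize and complete at the generic point $\q$ of their intersection. Then $\hat M$ becomes a free module over the local ring $V$ of the branch $J$, which is a discrete valuation ring with uniformizer $X_\eta$.

The two eigenvalues of $\eta$ occupy adjacent positions $a,a+1$ in $w$. Let $s$ be the corresponding reflection and put $\Phi=T_s\theta_{v,a}-\theta_{v,a}T_s$. The Bernstein relations show that $\Phi$ exchanges $M_w$ and $M_{sw}$, and that
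\[
\Phi^2=(q_v\theta_{v,a}-\theta_{v,a+1})(q_v\theta_{v,a+1}-\theta_{v,a}).
\]
On both modules this is a unit times $X_\eta$. As $M_w$ has rank one, the $V$-lengths of $M_{sw}/\Phi M_w$ and $M_w/\Phi M_{sw}$ add up to $1$.

On the other hand, $\q$ lies over a height one prime of the completion of $\Sinf[1/p]$. Over the corresponding complete discrete valuation ring, $M_w$ and $M_{sw}$ are finite free and self-dual. The adjoint of $\Phi$ is $-\Phi$, so the two maps are transposes up to sign, and their cokernels have equal length. This is a contradiction. By induction on $|J|$, every branch is in the support.
\end{proof}

\subsection{A lifting theorem}
We need some standard facts on characters; see \cite[Appendix A.2]{BLGGT} and \cite[Lemma 4.1.1]{CHT}. Let $L/F$ be totally real of degree $m$, and put $L'=LF'$. There are algebraic characters $\theta$ of $\Gamma_{L'}$ with $\theta\theta^c=\eps^{1-m}$ and any Hodge--Tate weights allowed by this identity. Each gives a parameter $\Ind\theta$ of type (U), whose forms at the real places are diagonal and so not alternating.

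Multiplying by a Teichm\"uller lift, we may give $\theta$ the reduction of any other such character. Multiplying by some $\xi/\xi^c$ of finite order, we may prescribe $\bar\theta$ at finitely many places $w$ of $L$, subject only to its restriction to $L_w^\times$. In particular we can make the image of $\Ind\bar\theta$ contain $\mu_\ell^m$: take a completely split place of $F$, and let $\bar\theta$ have ramification of order $\ell$ at exactly one place of $L$ above it.

\begin{thm}\label{thm:lifting}
Let $\rhobar$ be a good parameter of type \textup{(U)} with an automorphic lift $\rho_0$. Assume one of the following:
\begin{enumerate}
\item $p\nmid2m$ and $H^1(H,\gl_m)=0$;
\item $p=2$; the rank $m\geq5$ has the form $3^a$ or $4\cdot3^a$; the group $H$ is monomial, maps onto $S_m$ and contains $\mu_\ell^m$ for a large prime $\ell$; and $\rho_0$ is potentially crystalline at $2$ and potentially unramified elsewhere.
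\end{enumerate}
Then every tuple $\cC$ has the lifting property.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:C} and Lemma~\ref{lem:descent}, we may assume that $\rhobar$ is split and that $\cC$ contains a tuple $x$ of diagonal points. By Proposition~\ref{prop:raise} it is enough to find, after a further base change, an automorphic lift on the crystalline components through $x$ which is potentially unramified outside $p$.

(1) After a base change, $\rho_0$ occurs on $\bG$ at some level. So $\m$ occurs with coefficients in some Serre weight. Every Serre weight is a constituent of the reduction of an algebraic representation. Hence $\rhobar$ has an automorphic lift which is crystalline above $p$, and this lift is potentially diagonalizable by Theorem~\ref{thm:C}. Our hypotheses make $H$ adequate. In this situation \cite[Theorem A.4.1]{BLGG} gives an automorphic lift, unramified outside $p$, on any prescribed potentially diagonalizable components of regular weight.

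(2) Choose a totally real $L/F$ of degree $m$, disjoint from the fields in use, whose Galois closure has group $B_2=(\Z/3)^a$ or $A_4\times(\Z/3)^a$. Any two of the $m$ points lie in a cycle of length $3$ of an element of $B_2$. Choose $\bar\tau=\Ind\bar\theta$ with image containing $\mu_\ell^m$, and a character $\chi$ of $\Gamma_{F'}$ with $\chi\chi^c=\eps^{-(m-1)^2}$. By Lemma~\ref{lem:monbig}, with $d_1=5$ and $d_2=3$, the parameter $\rhobar\otimes\bar\tau\otimes\bar\chi$ of rank $m^2$ is good.

After base changes this parameter is split, $\chi$ is crystalline, and $\rho_0$ lies on the crystalline components through diagonal points $x_0$. Suppose first that $x_0\otimes x$ has regular weight. After another base change we have induced lifts $\tau$ and $\tau_0$ of $\bar\tau$ whose characters above $2$ are unramified twists of those of $x$ and $x_0$.

The lift $\rho_0\otimes\tau\otimes\chi$ is automorphic. By Lemma~\ref{lem:minimal}, the tuple of crystalline components through $x_0\otimes x\otimes\chi$ has the lifting property. The operation $\rho\mapsto\rho\otimes\tau_0\otimes\chi$ maps the crystalline components through $x$ into this same tuple, because components for the trivial representation are invariant under conjugation. So they have the lifting property by Lemma~\ref{lem:descent}, and Corollary~\ref{cor:exist} gives the required lift.

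In general we apply this twice, passing through diagonal points with widely spaced weights.
\end{proof}

\section{Patching argument: ordinary case}\label{sec:ord}

Let $G$, $p$ and $\rbar$ be as in Theorem~\ref{thm:B}, with $\rbar$ of rank $n$. Choose $d\geq1$ such that $m=n+2d\geq5$ is prime to $p$ if $p$ is odd, and has the form $3^a$ or $4\cdot3^a$ if $p=2$. Adding $d$ hyperbolic planes gives a group $G'$ with a parabolic subgroup $P$, whose Levi factor is $\GL_d(K')\times G(K)$.

Let $\bar s$ be the sum of $d$ copies of the unramified character of $\Gamma_K$ with value $z$, restricted to $\Gamma_{K'}$. Put
\[
\rbar'=\bar s\oplus(\rbar\otimes\bar\eps^{-d})\oplus\bar s^*,
\]
where $\bar s^*$ is the dual of $\bar s$ with respect to the multiplier. This is a parameter for $G'$, monomial in type (U). The decomposition grades the dual Lie algebra of $G'$. We choose $z\in\overline{\mathbb F}_p^\times$ outside a finite set, so that:
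\begin{itemize}
\item[(z1)] $H^0$ and $H^2$ vanish on the graded pieces of non-zero degree, both of this Lie algebra and of $\operatorname{End}(\rbar'^\flat)$;
\item[(z2)] $\bar s$ is the only subrepresentation of $\rbar'^\flat$ of rank $d$ whose determinant takes the value $\det\bar s(\varpi_K)$ at a fixed uniformizer $\varpi_K$ of $K$.
\end{itemize}

\subsection{Globalization}
\begin{prop}\label{prop:global}
There are a totally real field $F$ of even degree and a good parameter $\rhobar$ over $F$, unramified outside $p$, such that:
\begin{enumerate}
\item each $F_v$ with $v\mid p$ contains $K$, and $\rhobar|_{\Gamma_{F_v}}$ is the restriction of $\rbar'$;
\item $F_v=K$ for two places $\p_1,\p_2$;
\item every tuple of components has the lifting property.
\end{enumerate}
\end{prop}

\begin{proof}
Start with a totally real $F_0$ such that $F_0\otimes\Qp=K$. We first construct a good $\rhobar$ satisfying (1), allowing extensions of $F_0$ that are split above $p$.

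In type (U), choose a CM extension $F_0'$ with completion $K'$, not containing $\zeta_p$ if $p$ is odd. The parameter $\rbar'$ is induced from an \'etale algebra $\mathcal K$. By weak approximation there is a totally real $L/F_0$ with completion $\mathcal K$, whose Galois closure has group $S_m$ and is disjoint from $F_0'(\zeta_{p^\infty})$. Choose $\theta$ so that $\Ind\theta$ has regular weight, and its reduction $\rhobar$ restricts to $\rbar'$ and has image containing $\mu_\ell^m$. It is good by Lemma~\ref{lem:monbig}. For odd $p$, the proof of that lemma also gives $H^1(H,\gl_m)=0$.

In types (B) and (C), \cite[Proposition 3.2]{Cal} realizes $\GSp_m(k_0)$ or $\SO_m(k_0)$ as a Galois group, with prescribed behaviour at $p$ and at infinity, and disjointly from any given field. In type (B) we then pass to the field on which the multiplier equals $\bar\eps^{1-m}$. This field is totally real and split above $p$. For large $k_0$, Lemma~\ref{lem:clbig} shows that $\rhobar$ is good. In type (C) we also fix beforehand a representation $\Ind\psi$ of determinant $\eps^{-m}$, induced from an imaginary quadratic field, whose reduction is irreducible over the cyclotomic tower. We take $\rhobar$ disjoint from it. Then $\rhobar\otimes\Ind\bar\psi$ is a good parameter of type (B) and rank $2m$.

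In all cases a base change split above $p$ removes the ramification outside $p$.

Next we find a totally real Galois extension $F_2/F_0$, disjoint from the fields in use, over which $\rhobar$ has an automorphic lift. In type (C) we ask this of $\rhobar\otimes\Ind\bar\psi$ instead. In type (U) this is the potential automorphy of the irreducible, regular, odd polarized compatible system $\Ind\theta$ \cite[Theorem 5.4.1]{BLGGT}. In the other types it is the potential automorphy of symplectic mod $p$ representations with our multiplier, for odd $p$ \cite[Theorem 3.1.2]{BLGGT}.

Take a real quadratic field $\Q(\sqrt D)$, split at $p$ and disjoint from everything so far. By Theorem~\ref{thm:lifting} and Lemma~\ref{lem:descent}, property (3) holds over $F_2(\sqrt D)$. In type (C), for a given weight, we first replace $\psi$ by $\psi(\psi/\psi^c)^b$ with $b$ large and divisible. This keeps $\bar\psi$ fixed and makes the tensor product regular.

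Finally let $F_1\subset F_2$ be the decomposition field over $F_0$ of a place above $p$, and put $F=F_1(\sqrt D)$. Then (2) holds. The extension $F_2(\sqrt D)/F$ is solvable, so (3) descends to $F$.
\end{proof}

There is a group $\bG/F$ as in Sect.~\ref{sec:patch} which is $G'$ at $\p_1$ and $\p_2$, and quasi-split at the other finite places. Indeed, the obstruction is a product of local signs, and these cancel in pairs. We patch on this group.

\subsection{Ordinary parts}\label{sec:ordparts}
Fix $U_0$ and finitely many pairs $(\lambda,\sigma)$ for $G$. Choose a weight $\lambda_+$ for $\GL_d(K')$ in which $\bar s$ has a crystalline lift. We take its entries so negative that each $\lambda'=(\lambda_+^*,\lambda,\lambda_+)$ is dominant for $G'$.

By (z1), the lifts of $\rbar'$ that preserve an isotropic summand lifting $\bar s$ form a closed subscheme $\Spec R^P\subset\Spec R_{\rbar'}$, which is formally smooth over $R_{\bar s}\ctimes R_{\rbar}$. Write $s$, $r\otimes\eps^{-d}$, $s^*$ for the graded pieces of such a lift $r'$. Suppose that $s$ has weight $\lambda_+$ and $r$ has weight $\lambda$. By (z1) and the order of the weights, $H^1_f=H^1$ for the extensions involved. So $r'$ has weight $\lambda'$, and its Weil--Deligne representation is the direct sum of those of the three pieces.

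Let $R^{\ord}$ be the quotient of $R^P$ on which $s$ is crystalline of weight $\lambda_+$. It is flat over $R_{\rbar}$. By the dimension formula of Sect.~\ref{sec:locrings}, the preimage in $\Spec R^{\ord}$ of a component of weight $\lambda$ is a union of components of weight $\lambda'$ for $\rbar'$.

On the automorphic side, put $M_0=\GL_d(\O_{K'})\times U_0$. Choose an $M_0$-stable graded lattice in the standard module of $G'$. Let $N_0$ be its stabilizer in the unipotent radical of $P$, and let $J_1$ be a deep principal congruence subgroup. Then $J=M_0N_0J_1$ has an Iwahori decomposition, and each $\sigma$ extends to $J$. Let $\alpha$ be the element $\varpi_K\in\GL_d(K')$, which contracts $N_0$.

Tensor constructions give a $J$-stable lattice in $V_{\lambda'}$, graded by the centre of $\GL_d(K')$. Its lowest graded piece is a lattice in $V_{\lambda_+}\otimes V_\lambda$. Rescale the action of $\alpha$ so that it is the identity on this piece. It is then divisible by $\varpi$ on the other pieces. So $\mathbf U=[J\alpha J]$ acts on integral forms with coefficients in $V_{\lambda'}\otimes\sigma$. The \emph{ordinary part} is the localization at the residual eigenvalue
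\[
\bar u=(\det\bar s\cdot\bar\eps^{d(d-1)/2})(\varpi_K).
\]
Modulo $\varpi$, the operator $\mathbf U$ kills the forms with values in the kernel of the projection to the lowest piece. That projection therefore induces an isomorphism on ordinary parts modulo $\varpi$.

\begin{lemma}\label{lem:ord}
Let $r'$ be a lift of $\rbar'$ of weight $\lambda'$ with $\phi_{r'}$ tempered. The ordinary part of $(\Pi(\phi_{r'})\otimes\sigma)^J$ vanishes unless $r'$ is a point of $R^{\ord}$ with $r$ of weight $\lambda$. In that case its dimension is $\dim(\Pi(\phi_r)\otimes\sigma)^{U_0}$.
\end{lemma}

\begin{proof}
By Casselman's canonical lifting, the finite slope part is the space of $M_0$-invariants in the Jacquet module tensored with $\sigma$. Let $\pi_+\otimes\pi_0$ be a constituent of the normalized Jacquet module. By (L2), $D_+=\rec(\pi_+)^{ss}|\cdot|^{(1-m)/2}$ is a summand of $\WD(r'^\flat)^{ss}$. On $\GL_d(K')$ we have $\delta_P^{1/2}=|\det|^{(m-d)/2}$. So $\mathbf U$ acts on this constituent by
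\[
u=\det D_+(\varpi_K)\cdot\prod_{\kappa:K'\to\bQp}\kappa(\varpi_K)^{-h_\kappa}\cdot\eps(\varpi_K)^{d(d-1)/2},
\]
where $h_\kappa$ is the sum of the $d$ smallest Hodge--Tate weights of $r'^\flat$ at $\kappa$.

Suppose that $u$ is a unit. The Newton polygon lies above the Hodge polygon, so the two polygons touch at $d$, and $D_+$ consists of the $d$ smallest slopes. By regularity both polygons break there. Thus $D_+$ underlies a weakly admissible subobject. It gives a subrepresentation $s\subset r'^\flat$ of weight $\lambda_+$, which is isotropic for weight reasons, and $u=(\det s\cdot\eps^{d(d-1)/2})(\varpi_K)$. By (z2), $u$ lifts $\bar u$ exactly when $s$ lifts $\bar s$.

Conversely, suppose that such an $s$ exists. Its slopes are smaller than all the others, so (L4) applies. The ordinary part of the Jacquet module is then the tensor product of $\Pi(\phi_r)$ and the generic representation attached to $s$. The latter has a line of $\GL_d(\O_{K'})$-invariants if $s$ is crystalline, and no invariants otherwise.
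\end{proof}

\section{Main results}\label{sec:main}

\subsection{Supports and cycles}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $\rhobar$ from Proposition~\ref{prop:global} and apply Proposition~\ref{prop:rank}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:degenerate} we may assume that $\rbar$ is monomial in type (U). Fix finitely many pairs $(\lambda,\sigma)$, and let $\mathcal Y$ be the set of prime cycles occurring in their $Z(\lambda,\sigma)$. We prove the following claim.

\medskip
\emph{For each $Y\in\mathcal Y$ there are rational numbers $\mu_Y(a)\geq0$ such that, for each of the fixed pairs, the coefficient of $Y$ in $Z(\lambda,\sigma)$ is $\sum_a[\overline{V_\lambda\otimes\sigma}:a]\,\mu_Y(a)$.}
\medskip

This implies the theorem. Choose virtual smooth representations $\sigma_a$ with reduction $a$, and put $Z_a=Z(0,\sigma_a)$. Apply the claim to a set containing the constituents of all the $\sigma_a$ and any given $(\lambda,\sigma)$. It gives $Z_a=\sum_Y\mu_Y(a)Y\geq0$, together with the required identity.

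To prove the claim we may assume $\mathcal Y\neq\emptyset$, so that $\rbar'$ has a lift of regular weight. At each $v\mid p$ other than $\p_1,\p_2$, fix $(\lambda_v,\sigma_v)$ with some $m(\sigma_v,\cC_v)>0$. This is possible by Proposition~\ref{prop:global}(1), because $\bG$ is quasi-split at $v$. For a tuple $\cC'$ at these places, put $m(\cC')=\prod_vm(\sigma_v,\cC'_v)$.

By \eqref{eq:Rinf}, adding a redundant variable if $e=0$, we can write $\Rinf=R^+/(f)$ with $R^+$ a power series ring over $\Rloc$. Let $A(\cC')$ be the quotient of $R^+$ defined by $\cC'$ and by $R^{\ord}$ at $\p_1$ and $\p_2$. It is flat over $R_{\rbar}\ctimes R_{\rbar}$. Each $\Rinf(\cC)$ is finite over $\Sinf$, so $(\varpi,f)$ has codimension $2$ on each component of $R^+(\cC)$. For $Y_1,Y_2\in\mathcal Y$ we can therefore form the proper intersection
\[
\langle Y_1,Y_2\rangle=\sum_{\cC'}m(\cC')\,\operatorname{div}(f)\cdot\big(\text{the pullback of }Y_1\times Y_2\text{ to }A(\cC')\big).
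\]
This is a non-zero effective cycle on $\Spec\Rinf/\varpi$, lying over $Y_1\times Y_2$. Extend it bilinearly.

Take two of the fixed pairs $(\lambda_i,\sigma_i)$, and let $M^{\ord}$ be the ordinary part, at both $\p_1$ and $\p_2$, of the corresponding patched module. Proposition~\ref{prop:rank} and Lemmas~\ref{lem:ord} and~\ref{lem:tempered} give its generic ranks. The rank is $m(\sigma_1,\cC_1)\,m(\sigma_2,\cC_2)\,m(\cC')$ on each component of $A(\cC')/(f)$ over $\cC_1\times\cC_2$, and it is zero on all other components. These components are generically reduced. The module is $\O$-flat, and intersection with $\operatorname{div}(\varpi)$ commutes with intersection with $\operatorname{div}(f)$. Hence
\begin{equation}\label{eq:cycles}
Z(M^{\ord}/\varpi)=\langle Z(\lambda_1,\sigma_1),Z(\lambda_2,\sigma_2)\rangle .
\end{equation}

By Sect.~\ref{sec:ordparts}, $M^{\ord}/\varpi=\overline M(\overline W_1\otimes\overline W_2)$. Here $\overline W_i$ is the reduction of a lattice in $V_{\lambda_i}\otimes\sigma_i$, and $\overline M$ is the following exact functor: tensor with the reduction of a lattice in $V_{\lambda_+}$ at both places, extend to $J\times J$, patch, and take the ordinary part. By exactness, the cycle $Z(\overline M(-))$ depends only on the semisimplification of the coefficients, so the choice of lattices plays no role.

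Now let $Y\in\mathcal Y$ occur in $Z_0=Z(\lambda_0,\sigma_0)$, and choose a prime $\mathfrak P$ occurring in $\langle Y,Y\rangle$. It has height one in a flat pullback of $Y\times Y$. So its image in $Y\times Y$ has height at most one. This image dominates at least one of the two factors, since otherwise it would contain a regular sequence $y_1\otimes1$, $1\otimes y_2$. Exchanging $\p_1$ and $\p_2$ if necessary, assume that it dominates the first.

Then $\mathfrak P$ does not occur in $\langle Y',Z_0\rangle$ for $Y'\neq Y$, and it occurs in $\langle Y,Z_0\rangle$ with some multiplicity $c>0$. Comparing the coefficients of $\mathfrak P$ in \eqref{eq:cycles} proves the claim, with
\[
\mu_Y(a)=c^{-1}\operatorname{length}\overline M(a\otimes\overline W_0)_{\mathfrak P}.\qedhere
\]
\end{proof}

\begin{corollary}
Let $G$ and $p$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item Suppose that $G$ is unramified and $U_0$ is hyperspecial. For every $\lambda$, the crystalline lifting ring satisfies $Z(R^{\lambda,\mathrm{cr}}_{\rbar}/\varpi)=\sum_a[\overline V_\lambda:a]\,Z_a$.
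\item For $G=\GL_n$, the cycles $Z_a$ compute the special fibres of all potentially crystalline and potentially semi-stable lifting rings of regular weight and fixed inertial type, as predicted in \cite{EG}.
\end{enumerate}
The corresponding identities of Hilbert--Samuel multiplicities hold as well.
\end{corollary}

\begin{proof}
For (1), take $\sigma$ trivial and use (L3). For (2), take $\sigma$ dual to the crystalline or semi-stable type given by the inertial local Langlands correspondence. Then $m(\sigma,\cC)$ is $1$ on the components of the ring in question and $0$ on all others. Multiplicities are linear in cycles.
\end{proof}

Taking $n=2$ and $K=\Q_2$ in (2) recovers the Breuil--M\'ezard theorem of \cite{Tung}.

\end{document}
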